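\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Generic breakdown for the Muskat problem beyond the turning time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an open set of smooth periodic graphs on which generic solutions of the 2D Muskat problem cease to exist in finite time, and we determine when and why. These graphs turn over at a time $T_1$. The problem remains well-posed in Sobolev spaces after the Rayleigh--Taylor condition is lost, up to a time $T_*=2T_1+O(T_1^2)$. The solution can be continued past $T_*$ if and only if the \emph{initial} graph is real analytic at certain points, which fails for a residual set of data. No Sobolev norm of the initial class blows up. The proof rests on writing the Muskat equation as a complex Burgers equation and on energy estimates along its characteristics, which need no sign condition. To our knowledge, this is the first generic breakdown theorem for the Muskat problem without boundaries.
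\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Muskat problem governs two incompressible, immiscible fluids moving through a porous medium \cite{Muskat}. We work in two dimensions, with equal viscosities and no surface tension. With all physical constants set to $1$, the velocity $u$, the pressure $P$ and the density $\rho$ satisfy
\[
u=-\nabla P-(0,\rho),\qquad \nabla\cdot u=0,\qquad \partial_t\rho+u\cdot\nabla\rho=0 ,
\]
where $\rho=1$ below the interface and $\rho=0$ above it. We take the interface $z=z_1+iz_2$ to be $2\pi$-periodic in the horizontal direction. Up to a reparametrization, it solves the contour equation of C\'ordoba and Gancedo \cite{CG},
\begin{equation}\label{contour}
\partial_t z(x)=\frac1{2\pi}\int_\T \Re k\big(z(x)-z(y)\big)\,\big(z'(x)-z'(y)\big)\,dy,
\qquad k(\zeta)=\frac12\cot\frac\zeta2 ,
\end{equation}
where $\T=\R/2\pi\mathbb Z$. The Rayleigh--Taylor condition holds exactly where $z_1'>0$. The equation is parabolic there, and backward parabolic where $z_1'<0$. It is locally well-posed in Sobolev spaces for graphs, and ill-posed in the unstable regime \cite{CG,SCH}.

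The theory for graphs is now extensive. Cameron \cite{Cam} proved global regularity for slopes less than $1$. C\'ordoba and Lazar \cite{CL} in 2D, and Gancedo and Lazar \cite{GL} in 3D, allowed arbitrarily large slopes when the critical Sobolev norm is small. Further critical and large-slope results are due to Alazard and Nguyen \cite{AN1,AN2}, to Chen, Nguyen and Xu \cite{CNX}, and to Xu, Cameron, Chen, Hu and Nguyen \cite{XCC}. Constantin, Gancedo, Shvydkoy and Vicol \cite{CGSV} showed that solutions persist while the slope is bounded and uniformly continuous. As noted in \cite{GL}, such solutions may come arbitrarily close to turning over, but the dissipation on which the estimates rely vanishes in that limit.

Much less is known on the other side of this threshold. Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} proved that some graphs do turn over. Castro, C\'ordoba, Fefferman and Gancedo \cite{CCFG} constructed solutions which then leave $C^4$, whereas C\'ordoba, G\'omez-Serrano and Zlato\v s \cite{CGZ} found solutions which become graphs again. Shi \cite{Shi1,Shi2} proved that smooth solutions are analytic away from their vertical tangents, and analyzed the degeneracy at these points. Turned interfaces can also be continued by weak mixing solutions \cite{CFM}. Singularities of a different nature arise from contact with a bottom \cite{Zl} and, for smooth densities, from cascades of oscillations \cite{Dai,Zh}.

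The singular solutions of \cite{CCFG} are obtained by solving backward in time from a specially prepared interface. They leave three questions open. Is breakdown typical or exceptional? How long does a solution survive once it has turned over? What goes wrong at the end? Our aim is to answer these questions for all graphs close to a nondegenerate turning configuration.

The answer can be guessed from the model $\partial_tu=-(T_1-t)\Lambda u$, with $\Lambda=|\partial_x|$, whose solution is
\[
\hat u(n,t)=e^{-|n|\,t(T_1-t/2)}\,\hat u(n,0).
\]
The analyticity gained while $t<T_1$ is spent while $t>T_1$. At time $2T_1$ the initial roughness reappears, and one can go further only if $u(0)$ was analytic. This is the mechanism of Mizohata's operator \cite{Mi} and of the delayed loss of stability in ordinary differential equations \cite{Ne}. To prove it for the Muskat problem, one has to control a quasilinear nonlocal equation of mixed type up to the exact boundary of the domain of analyticity, until this boundary returns to the real axis. Any loss in the width of the domain would leave a time interval on which nothing is known.

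We achieve this by showing that the Muskat equation is exactly a first-order equation with holomorphic coefficients in a wedge of $\C^2$, and by following its characteristics. Several ingredients come from earlier work. Domains of analyticity of variable width were introduced for this problem in \cite{CCFG}, and complex contours are central in \cite{Shi1,Shi2}. Complex characteristics were used for vortex sheets in \cite{CO} and for the Muskat problem in \cite{SCH}, and the Schwarz function was used for two-phase Hele-Shaw flows in \cite{Ho}. Our use of holomorphic flows is in the spirit of \cite{BGT}, and uniqueness is obtained by the logarithmic convexity method of \cite{AgN}.

\section{Main result}

To follow an interface through a vertical tangent, we write it as a graph in a slanted direction. Fix $a>0$, put $\nu=-a+i$, and consider
\[
z(x,t)=x+\nu g(x,t),\qquad g(\cdot,t):\T\to\R .
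\]
Every periodic graph with slope larger than $-1/a$ has this form, with no upper bound on the slope. For $\mu\in\{\nu,\bar\nu\}$ let $z_\mu=x+\mu g$, and write $\delta\phi=\phi(x)-\phi(y)$. By \eqref{contour}, the curve moves with the normal velocity of the fluid if and only if
\begin{equation}\label{M1}\tag{$\mathcal M_1$}
\partial_tg(x)=\int_\T K(x,y)\,\delta g'\,dy,\qquad K(x,y)=\frac1{4\pi}\sum_\mu k(\delta z_\mu).
\end{equation}
A \emph{classical solution} on a time interval $I$ is a solution in $C(I;C^3)\cap C^1(I;C^1)$. We set
\[
\sigma=\frac14\sum_\mu\frac1{z_\mu'}=\frac{z_1'}{2|z'|^2},\qquad
v=\mathrm{p.v.}\!\int_\T K\,dy,\qquad \omega=-(\partial_t-v\partial_x)\sigma .
\]
Thus $\sigma$ is the Rayleigh--Taylor coefficient and $\omega$ is the rate at which it decreases. Computing $\partial_t\sigma$ from \eqref{M1}, we regard $\omega$ as a functional of $g$. The subscript $0$ refers to the initial data.

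Given $M,\gamma>0$ and $0<\varepsilon<\gamma$, let $\U$ be the open set of all $g_0\in H^6(\T)$ such that
\[
\|g_0\|_{H^6}<M,\qquad 0<\min\sigma_0<\varepsilon,\qquad \max(\sigma_0,\omega_0)>\gamma\ \text{ on }\T .
\]
These are steep graphs which are getting steeper. For $g_0\in\U$ we put
\[
\tau=\Big(\max_\T\frac{\omega_0}{\sigma_0}\Big)^{-1}\in(0,\varepsilon/\gamma).
\]

\begin{theorem}\label{main}
Let $\varepsilon$ be small enough, depending on $a,M,\gamma$. For each $g_0\in\U$ there are times
\[
T_1=\tau+O(\tau^2),\qquad T_*=2\tau+O(\tau^2),
\]
and a nonempty compact set $\E\subset\T$, with the following properties.
\begin{enumerate}[(i)]
\item There is a unique classical solution $g$ on $[0,T_*]$. It is real analytic in $x$ for $0<t<T_*$. The interface is a graph for $t<T_1$, and is not a graph for $T_1<t\le T_*$.
\item One has $\sup_{[0,T_*]}\|g\|_{H^6}\le C$. If $g_0\in H^m$ with $m>6$, then $g\in L^\infty(0,T_*;H^m)$. The time $T_*$ depends continuously on $g_0$, and so does $g\in C([0,T];H^s)$ for $T<T_*$ and $s<6$.
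\item The solution extends past $T_*$ as a classical solution if and only if $g_0$ is real analytic in a neighborhood of $\E$.
\end{enumerate}
The constants depend only on $a,M,\gamma$.
\end{theorem}

\begin{cor}\label{generic}
For suitable $a,M,\gamma$, the set $\U$ is not empty. For a residual set of $g_0\in\U$, no classical solution exists beyond $T_*$. The same holds in $\U\cap H^m$ for $m>6$ and in $\U\cap C^\infty$.
\end{cor}

The same method almost characterizes the overturned interfaces from which the problem can be solved.

\begin{theorem}\label{local}
Let $g_0\in H^6(\T)$. If $g_0$ is real analytic near $\{\sigma_0\le0\}$, then \eqref{M1} has a classical solution on some interval $[0,T]$ with $T>0$. Conversely, if such a solution exists, then $g_0$ is real analytic in $\{\sigma_0<0\}$.
\end{theorem}

\begin{remark}
For generic $g_0\in\U\cap C^\infty$, the interface is $C^\infty$ and satisfies the arc-chord condition on the closed interval $[0,T_*]$, and yet it cannot be continued. Hence no continuation criterion in terms of Sobolev or H\"older norms and the arc-chord constant holds after turning.
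\end{remark}

\begin{remark}
Call $g_\sharp\in H^6$ a \emph{nondegenerate turning configuration} if $\min\sigma_\sharp=0$ and $\omega_\sharp>0$ wherever $\sigma_\sharp=0$. For suitable $M$ and $\gamma$, the set $\U$ contains every $g_0$ close to $g_\sharp$ with $\sigma_0>0$. So the theorem applies near each such configuration. Downward vertical tangents are covered by the reflection $z_1\mapsto-z_1$.
\end{remark}

\begin{remark}
Our results are two-dimensional, and the breakdown occurs in the unstable regime. They do not decide whether a solution whose slope stays bounded can become singular.
\end{remark}

The article is organized as follows. Section \ref{s:form} gives the new formulation and Section \ref{s:not} the functional setting. The energy estimates are in Section \ref{s:est}. We construct solutions in Section \ref{s:ex}, compute $T_1$ and $T_*$ in Section \ref{s:time}, and prove the breakdown in Section \ref{s:break}. Uniqueness is proved in Section \ref{s:uniq}, which does not depend on Section \ref{s:break}.

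\section{A new formulation of the Muskat problem}\label{s:form}

Let $g\in C(I;C^3)$. The curve $z_\mu(\T,t)$ divides the cylinder $\C/2\pi\mathbb Z$ into two parts. Let $\Omega_\mu(t)$ be the upper one, which lies to the left of the curve, and set
\[
C_\mu(\zeta,t)=\frac1{4\pi}\int_\T k\big(\zeta-z_\mu(y,t)\big)\,dy,\qquad \zeta\in\Omega_\mu(t).
\]
This function is holomorphic. By the Plemelj--Privalov theorem it is $C^1$ up to the boundary, continuously in $t$. On the \emph{wedge}
\[
\W_t=\{(x,w):\ x+\mu w\in\Omega_\mu(t)\ \text{for }\mu=\nu,\bar\nu\}
\]
we define the holomorphic functions
\[
A(x,w,t)=\sum_\mu C_\mu(x+\mu w,t),\qquad
B(x,w,t)=\sum_\mu\frac1\mu\Big(C_\mu(x+\mu w,t)+\frac i4\Big).
\]
The real graph of $g(\cdot,t)$ lies on the boundary of $\W_t$.

\begin{prop}\label{form}
Equation \eqref{M1} is equivalent to
\begin{equation}\label{M2}\tag{$\mathcal M_2$}
\partial_tg=A(x,g,t)\,\partial_xg+B(x,g,t).
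\end{equation}
Moreover, $A(x,g(x,t),t)=\lambda(x,t):=v-i\sigma$.
\end{prop}

\begin{proof}
We have $\mu\,\delta g'=\delta z_\mu'$ and $\mathrm{p.v.}\int k(\delta z_\mu)z_\mu'(y)\,dy=0$. Hence \eqref{M1} reads
\[
\partial_tg=\sum_\mu\frac{z_\mu'}{\mu}\,v_\mu,\qquad v_\mu=\frac1{4\pi}\,\mathrm{p.v.}\!\int_\T k(\delta z_\mu)\,dy .
\]
The Plemelj formula gives $C_\mu(z_\mu(x))=v_\mu-i/(4z_\mu')$. Since $z_\mu'/\mu=g'+1/\mu$, both assertions follow.
\end{proof}

The \emph{characteristics} are the solutions of
\begin{equation}\label{char}
\dot x=-A(x,w,t),\qquad \dot w=B(x,w,t).
\end{equation}
We extend $C_\mu$ across the boundary as a $C^1$ function, continuous in $t$, by a standard reflection. Then \eqref{char} has a $C^1$ flow $\Phi_{t,s}$. We shall use two facts.
\begin{itemize}
\item Along a characteristic which stays in $\overline{\W_t}$, the differential of the flow is complex linear, because $dA$ and $dB$ are.
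\item A holomorphic solution of \eqref{M2} whose graph lies in the wedge is a union of characteristics.
\end{itemize}

\begin{lemma}\label{trans}
Let $g$ be a classical solution with $\sigma(x_0,t_0)\ne0$. Let $d_\mu$ be the signed distance from $x+\mu w$ to $z_\mu(\T,t)$, positive in $\Omega_\mu(t)$. Near the point $(x_0,g(x_0,t_0),t_0)$, the derivatives of $d_\nu$ and $d_{\bar\nu}$ along characteristics both have the sign of $\sigma(x_0,t_0)$.
\end{lemma}

\begin{proof}
At that point, \eqref{M2} gives $\dot x+\mu\dot w=\partial_tz_\mu-\lambda z_\mu'$. The component of $-\lambda z_\mu'$ along the normal $iz_\mu'/|z_\mu'|$ is $\sigma|z_\mu'|$. We conclude by continuity.
\end{proof}

This gives a short proof, for $C^3$ solutions, of the analyticity discovered by Shi \cite{Shi1}.

\begin{lemma}\label{ana}
Let $g$ be a classical solution on $I$, let $t_0\in I$ be smaller than $\sup I$, and suppose that $\sigma(x_0,t_0)<0$. There is $r>0$ such that, for all $t\in I$ with $|t-t_0|<r$, the function $g(\cdot,t)$ extends holomorphically to the disc $|x-x_0|<r$.
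\end{lemma}

\begin{proof}
Fix $t$ near $t_0$. For $\alpha$ near $x_0$ and $s\ge t$ near $t$, put
\[
(X,W)=\Phi_{t,s}\big(\alpha,g(\alpha,s)\big).
\]
By Lemma \ref{trans}, this backward characteristic stays in the closed wedge. By \eqref{M2},
\[
\partial_s(X,W)=d\Phi_{t,s}\,(A,\partial_tg-B)=d\Phi_{t,s}\big(\lambda\,(1,g')\big)=\lambda(\alpha,s)\,\partial_\alpha(X,W).
\]
At $s=t$ we have $X=\alpha$ and $\Im\partial_sX=-\sigma>0$. So $(\alpha,s)\mapsto X$ is a local diffeomorphism onto a set containing an upper half disc centered at $x_0$, of radius independent of $t$. The identity above gives $dW=(W_\alpha/X_\alpha)\,dX$. Hence $W$ is a holomorphic function of $X$ in that half disc, with the real boundary values $g(\cdot,t)$. The Schwarz reflection principle ends the proof.
\end{proof}

\section{Functional setting and notations}\label{s:not}

All functions are $2\pi$-periodic. Let $H$ be the Hilbert transform, $\Lambda=H\partial_x$, and $\Pi=\frac12(1-iH)$. On functions of mean zero, $\Pi$ is the projection onto negative frequencies. For $h>0$ with $|h'|\le1$, set
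\[
D=\{x:\ |\Im x|\le h(\Re x)\},\qquad c=\{x:\ \Im x=h(\Re x)\}.
\]
If $\phi$ is holomorphic near $D$, then so is
\[
H\phi(x)=-\frac1\pi\int_ck(x-y)\,\delta\phi\,dy,
\]
and the contour can be moved freely inside $D$.

We recall two classical facts, valid with absolute constants for graphs $c$ of slope at most $1$ \cite{CMM,Ke}. First, $H$ is bounded on $L^2(c)$. Second, if $F$ is holomorphic on and below $c$ and vanishes at $-i\infty$, then
\begin{equation}\label{max}
\Big\|\sup_{s\ge0}|F(\cdot-is)|\Big\|_{L^2(c)}\le C\|F\|_{L^2(c)} .
\end{equation}

Let $g$ be holomorphic near $D$ and real on $\R$. For $m\ge1$ we put
\[
G_m=\Pi\partial^mg,\qquad G_m^*(x)=\overline{G_m(\bar x)},\qquad N_m=\|G_m\|_{L^2(c)} .
\]
Then $\partial^mg=G_m+G_m^*$, and $G_m$ is holomorphic on and below $c$. Apply \eqref{max} on each of the graphs $\Im x=\theta h(\Re x)$ with $|\theta|\le1$, and then Sobolev's inequality on that graph. We obtain
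\begin{equation}\label{emb}
\|G_m^*\|_{L^2(c)}+\|\partial^mg\|_{L^2(c)}+\|\partial^mg\|_{L^2(\T)}+\max_{1\le j<m}\sup_D|\partial^jg|\le CN_m .
\end{equation}

\begin{lemma}\label{ker}
For each $M'$ there is $h_*>0$ with the following property. If $N_6\le M'$ and $h\le h_*$, then $|\delta z_\mu|\ge C^{-1}|x-y|$ on $D\times D$, and
\[
K(x,y)=\frac{\sigma(x)}\pi\,k(x-y)+K_1(x,y),
\]
where $K_1$ is holomorphic and bounded in $C^3(D\times D)$. The functions $\sigma$ and $v=\int K_1\,dy$ are holomorphic, and bounded in $C^4(D)$ and $C^3(D)$ respectively. Finally, $(x,g(x))$ belongs to the wedge whenever $x\in D$ and $\Im x>0$. The constants depend only on $a$ and $M'$.
\end{lemma}

\begin{proof}
Any two points of $D$ are joined in $D$ by a path of comparable length. By \eqref{emb} and Taylor's formula along such paths, $q=\delta g/(x-y)$ is bounded in $C^4$. If $|x-y|\le\sqrt{h_*}$, compare $q$ with $g'(\Re x)$. Otherwise, compare it with $q(\Re x,\Re y)$. In both cases $q$ is within $C\sqrt{h_*}$ of a real number. As $|1+\mu q|\ge1/|\nu|$ for real $q$, the lower bound on $\delta z_\mu=(x-y)(1+\mu q)$ follows.

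Near the diagonal, $(x-y)K$ is a holomorphic function of $x-y$ and $q$, equal to $\sigma(x)/\pi$ when $y=x$. Taking one more difference quotient gives the bound on $K_1$. Lastly, $z_\mu$ is conformal and injective on $D$, so it sends the upper half of $D$ to the left of $z_\mu(\T)$.
\end{proof}

\begin{lemma}\label{op}
Under the assumptions of Lemma \ref{ker}, the following operators are bounded on $L^2(c)$:
\begin{enumerate}[(a)]
\item $\phi\mapsto\int_cK\,\delta\phi'\,dy-v\phi'+\sigma H\phi'$;
\item $\phi\mapsto\int_cL\,\delta\phi\,dy$, if $L(x,y)=r(x)k(x-y)+O(1)$ with $r$ bounded;
\item $\partial^i[H,b]\partial^{j-i}$, if $b\in C^{j+1}$ and $0\le i\le j$.
\end{enumerate}
The same holds on $L^2(\T)$ for real $g\in H^6$.
\end{lemma}

\begin{proof}
The operator in (a) equals $-\int K_1\phi'(y)\,dy=\int\partial_yK_1\,\phi(y)\,dy$. The one in (b) is $-\pi rH\phi$ plus terms with bounded kernels. In (c), the kernel $-\pi^{-1}k(x-y)\,\delta b$ of $[H,b]$ is of class $C^j$, and we integrate by parts.
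\end{proof}

\section{A priori estimates along the characteristics}\label{s:est}

In this section $g$ is a solution of \eqref{M1}, holomorphic near a moving domain $D_t$ as above, with $N_6\le M'$ and $0<h\le h_*$. By analytic continuation, \eqref{M1} holds in $D_t$ with $\T$ replaced by $c_t$, and Proposition \ref{form} holds in the upper half of $D_t$.

We assume that $c_t$ is parametrized by $X(\alpha,t)$, where
\begin{equation}\label{move}
\partial_tX=-\lambda(X,t),\qquad |\partial_\alpha X-1|\le\tfrac14 .
\end{equation}
Thus $(X,g(X,t))$ is a characteristic. The energy
\[
\mathcal N_m(t)=\|G_m(X(\cdot,t),t)\|_{L^2(\T)}
\]
is comparable to $N_m$.

\begin{prop}\label{energy}
For $m\ge6$ one has $|\frac d{dt}\mathcal N_m^2|\le C_m\mathcal N_m^2$. The constant $C_m$ depends only on $a$, $M'$, $m$ and an upper bound for $N_{m-1}$. In particular, $C_6$ depends only on $a$ and $M'$.
\end{prop}

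No assumption is made on the sign of $\sigma$, and the constants do not depend on $\min h$.

To prove the proposition, we differentiate \eqref{M1}. Its integrand is holomorphic and periodic in $y$, so $\partial_x$ may be replaced by $\partial_x+\partial_y$ under the integral sign. This gives
\[
\partial_t\partial^mg=\mathcal S+\mathcal T,\qquad \mathcal S=\int_{c_t}K\,\delta g^{(m+1)}\,dy .
\]
Here $\mathcal T$ is a finite linear combination of terms
\begin{equation}\label{terms}
\int_{c_t}k^{(l)}(\delta z_\mu)\prod_{i=0}^l\delta g^{(j_i)}\,dy,\qquad l\ge1,\quad j_i\ge1,\quad\sum_{i=0}^lj_i=m+1 .
\end{equation}

\subsection{Estimate of the less singular term $\mathcal T$}
We claim that $\|\mathcal T\|_{L^2(c_t)}\le C_mN_m$. Let $j_0$ be the largest index in \eqref{terms}.

If $j_0=m$, then $l=1$ and $j_1=1$. Since
\[
k'(\delta z_\mu)\,\delta g'=-\frac{g''(x)}{z_\mu'(x)^2}\,k(x-y)+O(1),
\]
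Lemma \ref{op}(b) and \eqref{emb} apply.

If $j_0\le m-1$, we use $|k^{(l)}(\delta z_\mu)|\le C|x-y|^{-l-1}$ and bound the integrand by a product of difference quotients. As $m\ge6$, every other index is at most $m-3$. By \eqref{emb}, the corresponding quotients are at most $CN_{m-1}$. The quotient $|\delta g^{(j_0)}|/|x-y|$ is bounded by the Hardy--Littlewood maximal function of $g^{(j_0+1)}$ on $c_t$, evaluated at $x$. The $L^2$ norm of this maximal function is at most $CN_m$. The claim follows.

\subsection{Estimate of the most singular term $\mathcal S$}
Write $G=G_m$. We have $HG'=iG'$ and $H(G^*)'=-i(G^*)'$. So Lemma \ref{op}(a) gives
\[
\mathcal S=\lambda G'+\tilde\lambda\,(G^*)'+R,\qquad\tilde\lambda=v+i\sigma,\qquad\|R\|_{L^2(c_t)}\le CN_m .
\]
The second term loses a derivative, but it disappears under $\Pi$. Indeed, $\Pi G'=G'$ and $\Pi(G^*)'=0$, whence
\[
\Pi\mathcal S=\lambda G'+[\Pi,\lambda]G'+[\Pi,\tilde\lambda](G^*)'+\Pi R .
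\]
By Lemma \ref{op}(c) and \eqref{emb}, the last three terms are bounded by $CN_m$ in $L^2(c_t)$.

\subsection{Energy inequality}
We have proved that
\[
\|\partial_tG-\lambda G'\|_{L^2(c_t)}\le C_mN_m .
\]
By \eqref{move}, the function $\partial_tG-\lambda G'$ evaluated at $X$ is the time derivative of $G(X(\alpha,t),t)$. The Cauchy--Schwarz inequality gives Proposition \ref{energy}.\qed

\section{Existence up to the return of the contour}\label{s:ex}

\begin{prop}\label{exist}
There are $T_0>0$ and $C$, depending only on $a$ and $M$, with the following property. Let $\|g_0\|_{H^6}\le M$. Let $\chi\ge0$ be smooth, possibly zero, and positive on $\{\sigma_0\le0\}$. Assume that $g_0$ is real analytic near $\operatorname{supp}\chi$, and put $h_0=\kappa\chi$ with $\kappa>0$ small enough.

Then there is a classical solution $g$ on an interval $[0,T]$, with $0<T\le T_0$ and $\|g\|_{H^6}\le C$. Let $(X,W)(\alpha,t)$ be the characteristic starting from $(x,g_0(x))$, where $x=\alpha+ih_0(\alpha)$, and write $X=\xi+i\eta$. Then:
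\begin{enumerate}[(1)]
\item $X(\cdot,t)$ parametrizes the graph $c_t$ of a Lipschitz function $h(\cdot,t)\ge0$, which is positive for $0<t<T$;
\item $g(\cdot,t)$ extends continuously to $D_t$ and holomorphically to its interior, $W=g(X,t)$, and $(X,W)\in\W_t$ whenever $\eta>0$;
\item $|\dot\xi+v(\xi,t)|+|\dot\eta-\sigma(\xi,t)|\le C\eta$;
\item either $T=T_0$, or $h(\cdot,T)$ vanishes somewhere.
\end{enumerate}
If $\chi=0$ and $g_0\in H^m$, then $g\in L^\infty(0,T;H^m)$.
\end{prop}

We use the Cauchy--Kovalevskaya theorem for \eqref{contour} proved in \cite{CCFGL}. It states that an analytic periodic curve satisfying the arc-chord condition launches, for a short time, a solution which is holomorphic in a strip. Its Picard iterates preserve the form $z=x+\nu g$, so it applies to \eqref{M1}.

\begin{proof}[Proof of Proposition \ref{exist}]
\emph{Step 1: analytic data and a positive initial contour.} Fix $M'$, and let $h_*$ be as in Lemma \ref{ker}. Suppose for now that $h_0>0$, that $\|h_0\|_{C^1}\le\min(h_*/2,1/8)$, and that $g_0$ is holomorphic near $D_0$ with $N_6\le M'/4$.

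Consider the maximal interval $[0,T)$, with $T\le T_0$, on which there is a solution satisfying the assumptions of Section \ref{s:est}. Lemma \ref{ker} bounds $\lambda$ and $\lambda'$. Together with Proposition \ref{energy}, this shows that for $T_0=T_0(a,M')$ small enough,
\[
N_6\le M'/2,\qquad h\le 3h_*/4,\qquad|\partial_\alpha X-1|\le1/5\qquad\text{on }[0,T).
\]
We claim that $T>0$, and that either $T=T_0$ or $\min h(\cdot,t)\to0$ as $t\to T$.

First, the solution can be continued from any time $t_0$ at which these bounds hold, $h>0$, and $g(\cdot,t_0)$ is holomorphic near $D_{t_0}$. Indeed, the Cauchy--Kovalevskaya theorem gives a solution in a thin strip $|\Im x|<2r$. For small $r$, the graph of $g(\cdot,t_0)$ over $\{r/2\le\Im x\le h+r\}$ is a compact subset of the open wedge. For a short time, the flow carries it to a holomorphic graph over $\{r\le\Im x\le h+r/2\}$. This graph agrees with the solution in the strip, since both are unions of characteristics. Reflection takes care of the lower half of the domain. In particular $T>0$.

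Next, suppose that $T<T_0$ and that $\min h$ has a positive limit. By the uniform bounds, $g$ and $X$ have limits at time $T$. For $t\le T$, the characteristics issued from $c_0$ stay in a compact subset of the open wedge, and $\partial_\alpha X\ne0$. Hence the flow carries the graph of $g_0$ over a thin neighborhood of $c_0$ to a holomorphic graph over a neighborhood of $c_t$, of width independent of $t\le T$. For $t<T$ this graph agrees with $g(\cdot,t)$ on $c_t$, so it is the analytic continuation of $g(\cdot,t)$. Therefore $g(\cdot,T)$ is holomorphic near $D_T$, and the solution can be continued. This contradiction proves the claim.

Properties (1), (2) and (4) now hold. Property (3) follows from \eqref{move}, because $v$ and $\sigma$ are Lipschitz on $D_t$ and real on $\R$. Induction on $m$ in Proposition \ref{energy} bounds $N_m$ on $[0,T]$ in terms of its initial value.

\emph{Step 2: the general case.} Let $g_0^n=e^{-2\Lambda/n}g_0$ and $h_0^n=h_0+1/n$. The function $F=\Pi\partial^6g_0$ is in the Hardy space of the lower half plane, and it continues across $\operatorname{supp}\chi$ as $\partial^6g_0-F^*$. Thus, for $\kappa$ small, $\|F(\cdot-is)\|_{L^2(c_0)}\le C_1M$ for all $s>0$, with $C_1$ absolute. Since $\Pi\partial^6g_0^n=F(\cdot-2i/n)$, Step 1 applies with $M'=4C_1M$ for large $n$. It provides solutions $g^n$ and contours $X^n$ on intervals $[0,T^n]$, with uniform bounds.

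There is $c_0'>0$ such that, at each $\alpha$, either $h_0\ge c_0'$ or $\sigma_0\ge c_0'$. Since $\sigma^n$ is uniformly Lipschitz, (3) gives $\eta^n\ge c_0't/4$ on a time interval independent of $n$. So $T^n$ is bounded below.

Along a subsequence, $T^n\to T'>0$, $X^n\to X$ uniformly, and $g^n\to g$ uniformly in time with values in $H^s(\T)$ for $s<6$. The limit is a classical solution on $[0,T']$. The functions $g^n$ are uniformly Lipschitz on their domains. By Montel's theorem and the lower bound in Lemma \ref{ker}, properties (2) and (3) pass to the limit, as do the characteristic equations. Either $T'=T_0$, or $\eta(\cdot,T')$ has a zero. We take for $T$ the first positive time at which $\eta$ has a zero, and $T=T_0$ if there is none. The $H^m$ bounds pass to the limit when $\chi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Proposition \ref{exist} gives the first assertion, and Lemma \ref{ana} gives the second.
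\end{proof}

\section{The turning time and the return time}\label{s:time}

Let $g_0\in\U$. We apply Proposition \ref{exist} with $\chi=0$, and denote by $T_*$ the resulting time $T$. We take $\varepsilon$ so small that $3\tau<\min(T_0,1)$.

The right-hand side of \eqref{M1} maps $C^{j+2}$ to $C^j$, and is Lipschitz on bounded sets. Since $g$ is bounded in $C^5$, it is Lipschitz in time with values in $C^3$. It follows that $\partial_t\sigma$ and $\omega$ are bounded in $C^2$, and that $\sigma$ and $\omega$ are Lipschitz in $(x,t)$.

At each point, either $\sigma_0>\gamma$, or $\sigma_0\ge\tau\omega_0>\gamma\tau$. In both cases $\sigma_0\ge\gamma\tau$. Therefore $\theta=\tau\omega_0/\sigma_0$ satisfies $|\theta|\le C$ and $\max\theta=1$.

Let $t\le\min(T_*,3\tau)$, and let $\xi(t)$ be any path with $\xi(0)=\alpha$ and $\dot\xi=-v(\xi,t)+O(t)$. Then $\frac d{dt}\sigma(\xi,t)=-\omega_0(\alpha)+O(t)$. Since $t^2\le C\tau\sigma_0$, we get
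\begin{equation}\label{sig}
\sigma(\xi(t),t)=\sigma_0(\alpha)\Big(1-\theta(\alpha)\frac t\tau+O(\tau)\Big).
\end{equation}
This applies to the real parts of the characteristics, by (3) and the bound $\eta\le Ct$. Integrating $\dot\eta=\sigma(\xi,t)+O(\eta)$, we find
\begin{equation}\label{eta}
\eta(\alpha,t)=\sigma_0(\alpha)\,t\,\Big(1-\theta(\alpha)\frac t{2\tau}+O(\tau)\Big).
\end{equation}
Since $\eta\ge0$ and $\max\theta=1$, we must have $T_*\le2\tau+O(\tau^2)<T_0$. By (4), the compact set
\[
\E=\{\alpha\in\T:\ \eta(\alpha,T_*)=0\}
\]
is not empty. For $\alpha\in\E$, \eqref{eta} gives $\theta(\alpha)T_*/\tau=2+O(\tau)$. Hence $T_*=2\tau+O(\tau^2)$, and \eqref{sig} yields
\begin{equation}\label{neg}
\sigma\big(X(\alpha,T_*),T_*\big)=-\sigma_0(\alpha)\big(1+O(\tau)\big)<0\qquad\text{for }\alpha\in\E .
\end{equation}
The Lipschitz bounds also give, for small $\varepsilon$,
\begin{equation}\label{nondeg}
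\sigma\ge-C\tau,\qquad\max(\sigma,\omega)\ge\gamma/2\qquad\text{on }\T\times[0,T_*].
\end{equation}

We now apply \eqref{sig} to the real flow $\dot\xi=-v(\xi,t)$, which is a diffeomorphism of $\T$. The first time at which $\sigma$ vanishes is $T_1=\tau+O(\tau^2)$. By \eqref{nondeg}, $\sigma$ decreases strictly along this flow wherever $\sigma<\gamma/2$. So $\min\sigma<0$ for $T_1<t\le T_*$. Together with Proposition \ref{exist} and the uniqueness proved in Section \ref{s:uniq}, this gives part (i) of Theorem \ref{main} and the bounds in part (ii).

For the continuous dependence, let $g_0^n\to g_0$ in $\U$. Along a subsequence, $T_*^n\to T'\ge\tau$, and the solutions and their contours converge on $[0,T']$, as in Step 2 above. By uniqueness, the limits coincide with $g$ and $X$ up to time $\min(T',T_*)$. The limit of $\eta^n$ has a zero at time $T'$, so $T'\ge T_*$. This limit is nonnegative and satisfies (3). Hence \eqref{neg} rules out $T'>T_*$. This completes the proof of part (ii).

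\section{Breakdown}\label{s:break}

We now prove part (iii) of Theorem \ref{main}.

\subsection{Analyticity on $\E$ is necessary}
Suppose that $g$ extends past $T_*$ as a classical solution, and let $\alpha_*\in\E$. By \eqref{neg} and Lemma \ref{ana}, for $t$ close to $T_*$ the function $g(\cdot,t)$ is holomorphic in a fixed disc centered at $X(\alpha_*,T_*)$. Choose $t_1<T_*$ such that this holds and $x_1=X(\alpha_*,t_1)$ lies in the disc. Then $g(\cdot,t_1)$ extends holomorphically across $c_{t_1}$ near $x_1$. Let $V$ be a small piece of its graph around $x_1$, and put
\[
V_0=\Phi_{0,t_1}(V).
\]

The set $V_0$ is a $C^1$ surface. By (2), it contains the arc $\{(\alpha,g_0(\alpha))\}$ for real $\alpha$ near $\alpha_*$. The characteristic issued from $\alpha_*$ stays in the closed wedge. So the tangent plane of $V_0$ at $\alpha_*$ is a complex line, which must be spanned by $(1,g_0'(\alpha_*))$. Hence $V_0$ is locally the graph of a $C^1$ function $\tilde g_0$ of a complex variable $\beta$. This function equals $g_0$ on $\R$, and $d\tilde g_0=g_0'\,d\beta$ at $\alpha_*$.

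Each map $\beta\mapsto\beta+\mu\tilde g_0(\beta)$ is therefore an orientation preserving local diffeomorphism which sends $\R$ into $z_\mu(\T,0)$. Thus $(\beta,\tilde g_0(\beta))\in\W_0$ for $\beta$ near $\alpha_*$ with $\Im\beta>0$.

The characteristics issued from these points stay in the wedge up to time $t_1$. On a short interval $[0,t_2]$, this follows from Lemma \ref{trans}, since $\sigma_0>0$. On $[t_2,t_1]$, they are close to the characteristic issued from $\alpha_*$, which lies in the open wedge.

The differential of the flow is complex linear along these characteristics, and $V$ is a complex curve. Hence $\tilde g_0$ is holomorphic in an upper half disc centered at $\alpha_*$. By Schwarz reflection, $g_0$ is real analytic near $\alpha_*$.

\subsection{Analyticity on $\E$ is sufficient}
Suppose that $g_0$ is real analytic near $\E$. Apply Proposition \ref{exist} again, now with $\chi>0$ on $\E$. We get a solution $\hat g$ on $[0,\hat T]$ and characteristics $(\hat X,\hat W)$. By uniqueness, $\hat g=g$ up to time $\min(\hat T,T_*)$. It suffices to show that $\hat T>T_*$. Assume the contrary, and let $\alpha\in\T$.

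If $\chi(\alpha)=0$, then $\hat X(\alpha,\cdot)=X(\alpha,\cdot)$ and $\alpha\notin\E$. So $\Im\hat X(\alpha,\hat T)>0$.

If $\chi(\alpha)>0$, then $\hat X(\alpha,t)$ starts strictly above $c_0=\T$ and never meets $c_t$. Indeed, at a meeting point, $\hat W$ and $W$ would both be the value of the continuation of $g(\cdot,t)$. Two characteristics with different initial points would then intersect, which is impossible. So again $\Im\hat X(\alpha,\hat T)>0$.

Since $\hat T\le T_*<T_0$, this contradicts (4).\qed

\subsection{Proof of Corollary \ref{generic}}
It is proved in \cite{CCFGL} that there is an analytic periodic curve satisfying the arc-chord condition, with
\[
z_1'>0\ \text{ on }\T\setminus\{0\},\qquad z_1'(0)=0,\qquad z_2'(0)>0,
\]
and for which the right-hand side of \eqref{contour} gives $\partial_tz_1'(0)<0$. The last condition does not depend on the parametrization or on the tangential velocity, because $z_1'(0)=z_1''(0)=0$.

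For small $a>0$ we have $z_1'+az_2'>0$. Taking $x=z_1+az_2$ as the parameter, we obtain an analytic nondegenerate turning configuration $g_\sharp$. Choose $M$ and $\gamma$ accordingly. Then $(1-s)g_\sharp\in\U$ for small $s>0$, and so $\U\cap C^\infty\neq\emptyset$.

For an interval $J$ with rational endpoints and an integer $n$, consider the set of functions which are smooth on $J$ and satisfy $|g^{(j)}|\le n^{j+1}j!$ there for all $j$. It is closed with empty interior in each $H^m$ and in $C^\infty$. Hence the nowhere analytic functions form a residual set in these spaces. For them, parts (i) and (iii) of Theorem \ref{main} exclude any classical solution beyond $T_*$.\qed

\section{Uniqueness}\label{s:uniq}

No energy estimate on the real line is available where $\sigma<0$. We use instead the fact that $\sigma$ is decreasing near its zeros.

\begin{lemma}
Let $g$ be the solution constructed in Section \ref{s:time}. Let $\tilde g$ be any classical solution on $[0,T]$, with $T\le T_*$ and $\tilde g(0)=g_0$. Then $\tilde g=g$.
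\end{lemma}

\begin{proof}
Norms and scalar products are those of $L^2(\T)$. The difference $\phi=\tilde g-g$ solves
\[
\partial_t\phi=\int_\T K\,\delta\phi'\,dy+\int_\T L\,\delta\phi\,dy,\qquad
L=\frac{\delta\tilde g'}{4\pi}\sum_\mu\mu\int_0^1k'(\delta z_\mu+s\mu\,\delta\phi)\,ds .
\]
Since $g$ and $\tilde g$ are real and of class $C^3$, the kernel $L$ is as in Lemma \ref{op}(b). Introduce the symmetric and antisymmetric operators
\[
S=\tfrac12(\sigma\Lambda+\Lambda\sigma),\qquad J=-\tfrac12(v\partial_x+\partial_xv),
\]
where $\sigma$ and $v$ are those of $g$. Lemma \ref{op} gives
\begin{equation}\label{diff}
\partial_t\phi+S\phi+J\phi=F,\qquad\|F\|\le C\|\phi\| .
\end{equation}

Recall that $\sigma\in C^4$, $v\in C^3$ and $\partial_t\sigma\in C^2$, with uniform bounds. By Lemma \ref{op}(c), we have $S=\sigma\Lambda+\frac12\sigma'H+R$, where $R$, $\partial_xR$ and $R\partial_x$ are bounded. The same lemma shows that $[v\partial_x,\Lambda]+v'\Lambda$ is bounded. Therefore, up to bounded operators,
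\[
\partial_tS+[J,S]=(\partial_t\sigma-v\sigma'+\sigma v')\Lambda=(\sigma v'-\omega)\Lambda .
\]

Put $b=\omega+(C_0-v')\sigma$. We choose $C_0$ large, depending on $a,M,\gamma$, and then $\varepsilon$ small. By \eqref{nondeg}, we get $b\ge\gamma/4$. Thus $\sqrt b\in C^2$, and
\[
\langle b\Lambda\phi,\phi\rangle=\|\Lambda^{1/2}(\sqrt b\,\phi)\|^2-\langle[\Lambda,\sqrt b]\phi,\sqrt b\,\phi\rangle\ge-C\|\phi\|^2 .
\]
Consequently,
\begin{equation}\label{garding}
\langle(\partial_tS+[J,S])\phi,\phi\rangle\le C_0\langle S\phi,\phi\rangle+C\|\phi\|^2 .
\end{equation}

Suppose that $\phi$ is not identically zero. Then there are $t_0<t_1$ with $\phi(t_0)=0$ and $\phi\ne0$ on $(t_0,t_1]$. On this interval let $Q=\langle S\phi,\phi\rangle/\|\phi\|^2$. By \eqref{diff} and \eqref{garding},
\[
\begin{aligned}
\|\phi\|^2\,\dot Q&=\langle(\partial_tS+[J,S])\phi,\phi\rangle-2\|(S-Q)\phi\|^2+2\langle(S-Q)\phi,F\rangle\\
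&\le(C_0Q+C)\|\phi\|^2 .
\end{aligned}
\]
Integrating from $t$ to $t_1$, we see that $Q$ is bounded below on $(t_0,t_1]$. Hence
\[
\frac d{dt}\log\|\phi\|=-Q+\frac{\langle F,\phi\rangle}{\|\phi\|^2}\le C .
\]
This gives $\|\phi(t_1)\|\le C\|\phi(t)\|$ for $t_0<t\le t_1$. Letting $t\to t_0$, we obtain $\phi(t_1)=0$, a contradiction.
\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
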